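\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\pt}{[\mathrm{pt}]}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Bend-and-break for symplectic manifolds]{Bend-and-break and characterizations of projective spaces for symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a holomorphically indecomposable class in a closed symplectic $2n$-manifold $X$. Suppose that $A$ has a non-zero genus zero Gromov-Witten invariant with a point insertion. We prove that the polynomial $D\mapsto\int_XD^n$ on $H^2(X)$ is divisible by $D(A)^{c_1(A)-1}$. This gives Mori's bound $c_1(A)\le n+1$, and Mukai's inequality $\sum(c_1(A_i)-1)\le n$ for linearly independent such classes. When equality holds, $X$ is simply connected and has the rational cohomology ring of a product of projective spaces. In particular, a manifold that is enumeratively rationally connected by an indecomposable class is a simply connected rational cohomology $\CP^n$. We also prove symplectic forms of the theorems of Kobayashi-Ochiai and Wi\'sniewski.
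\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}

Throughout, $(X,\Omega)$ is a closed connected symplectic manifold of dimension $2n>0$. Cohomology has rational coefficients unless others are given. Insertions are homogeneous cohomology classes, and $\pt\in H^{2n}(X)$ is the class of a point.

\begin{defn}
Let $A\in H_2(X;\Z)$ be non-zero.
\begin{enumerate}
\item $A$ is \emph{uniruled} if some invariant $\GW^A_{0,1+k}(\pt,a_1,\dots,a_k)$ is non-zero.
\item $A$ is \emph{rationally connecting} if some invariant $\GW^A_{0,2+k}(\pt,\pt,a_1,\dots,a_k)$ is non-zero.
\item $A$ is \emph{$\Omega$-indecomposable} if, for some $\Omega$-tamed $J$, it is not the sum of two or more classes of non-constant $J$-holomorphic spheres.
\end{enumerate}
The \emph{volume polynomial} of $X$ is the function $\vol(D)=\int_XD^n$ on $H^2(X)$.
\end{defn}

Our main theorem is the following.

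\begin{thm}\label{main}
Let $A_1,\dots,A_r$ be $\Omega$-indecomposable uniruled classes, no two of which are proportional in $H_2(X;\Q)$.
\begin{enumerate}
\item The polynomial $\vol(D)$ is divisible by $\prod_iD(A_i)^{c_1(A_i)-1}$. In particular,
\[ \sum_{i=1}^r\bigl(c_1(A_i)-1\bigr)\le n. \]
\item If the $A_i$ are linearly independent and equality holds, then $X$ is simply connected and there is a ring isomorphism
\[ H^*(X;\Q)\cong H^*\bigl(\CP^{c_1(A_1)-1}\times\dots\times\CP^{c_1(A_r)-1};\Q\bigr). \]
\end{enumerate}
\end{thm}

For a single class we can say more.

\begin{cor}\label{cor}
An $\Omega$-indecomposable uniruled class $A$ satisfies $c_1(A)\le n+1$, with equality if and only if $A$ is rationally connecting. In the case of equality:
\begin{enumerate}
\item $X$ is simply connected and $H^*(X;\Q)\cong H^*(\CP^n;\Q)$ as rings.
\item The integer $q=\GW^A_{0,2}(\pt,\pt)$ is non-zero, and $H^*(X;\F_p)\cong H^*(\CP^n;\F_p)$ as rings for every prime $p\nmid q$.
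\item If $q=\pm1$, then $X$ is homotopy equivalent to $\CP^n$.
\end{enumerate}
\end{cor}

So a uniruled class with $c_1\ge n+2$ breaks for every tamed almost complex structure.

The last theorem has no indecomposability hypothesis. We call $X$ \emph{Fano} if $[\Omega]$ is a positive multiple of $c_1(TX)$. Its \emph{minimal Chern number} $N$ is the positive generator of $c_1(\pi_2(X))$. We write $\star$ for the small quantum product.

\begin{thm}\label{fano}
Let $X$ be Fano with $\pt\star\pt\ne0$.
\begin{enumerate}
\item We have $N\le n+1$.
\item If $N=n+1$, then $X$ is simply connected and has the rational cohomology ring of $\CP^n$.
\item If $N=n\ge3$, then $X$ is simply connected and has the complex cohomology ring of $\CP^n$ or of a smooth quadric $n$-fold.
\item If $N>\frac n2+1$ and $c_1(TX)\star\pt$ is not nilpotent, then $b_2(X)=1$.
\end{enumerate}
\end{thm}

The closest earlier work is that of Pieloch \cite{P}. He proved that a manifold with a rationally connecting class has finite fundamental group, and that $b_2=1$ if this class is indecomposable. He asked whether the fundamental group can be non-trivial. Corollary \ref{cor} shows that it cannot be in the indecomposable case, and it determines the rational cohomology ring in all degrees.

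The models for our statements are theorems about projective manifolds. For unsplit covering families of rational curves, the bound $c_1\le n+1$ is Mori's bend-and-break \cite{Mo}. Cho, Miyaoka and Shepherd-Barron showed that equality characterizes $\CP^n$ \cite{CMS}. The inequality for several families is a case of the generalized Mukai conjecture \cite{BCDD}, and its equality case is due to Occhetta \cite{O}. Theorem \ref{fano} corresponds to theorems of Kobayashi-Ochiai \cite{KO} and Wi\'sniewski \cite{W}. Those proofs use positivity of intersections of subvarieties, which is not available here. In the symplectic category, Holmes \cite{H} has proved an analogue of Wi\'sniewski's theorem for Hamiltonian GKM spaces. We assume no group action.

\begin{rem}
Products of projective spaces give equality in Theorem \ref{main}. The class of a conic in $\CP^2$ shows that indecomposability cannot be dropped. The manifold $\CP^m\times\CP^m$ shows that the bound in Theorem \ref{fano}(iv) is sharp.
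\end{rem}

\begin{rem}
We do not settle Pieloch's question for arbitrary decomposable classes. Also, our conclusions concern cohomology and homotopy type only. We do not claim that $X$ is symplectomorphic to the model.
\end{rem}

\subsection{Idea of proof}

The spheres in an indecomposable class $A$ form an $S^2$-bundle $\pi:\sC\to M$ over a closed manifold, with a map $e:\sC\to X$. Put $\sigma(a)=\pi_!e^*a$. The Gromov-Witten invariants of $A$ are the numbers $\int_M\sigma(a_1)\cdots\sigma(a_k)$.

Two-point invariants vanish for degree reasons once $c_1(A)>n+1$. The difficulty is that a uniruled class may be detected only by an invariant with many insertions, and the degrees of these insertions place no bound on $c_1(A)$.

Choose $D\in H^2(X)$ with $D(A)=1$ and $D^n\ne0$. By Leray-Hirsch, every class $e^*a$ is an affine function $\ell(t)$ of $t=e^*D$, with slope $\sigma(a)$. The map $\pi_!$ acts on polynomials in $t$ as a difference quotient, that is, as the average of the derivative over a segment. If $\deg a>2$, then $D^{n-j}a^j=0$ for $1\le j\le n$. So we can integrate by parts without boundary terms, and each step exchanges a slope for a value of $\ell$. We find that $\sigma(D^n)\sigma(a)^k$ is a multiple of the average of $t^{n-1-k}\ell(t)^k$. This average depends only on the values of $D$ and $a$ at the two ends of the segment, so it is a combination of two-point invariants. Mori's bound follows. Replacing $D^n$ by other monomials gives the divisibility in Theorem \ref{main}.

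In the case of equality, the two-point operators carry $\pt$ to a non-zero multiple of $1$. Commuting a class past these operators shows that it lies in the ideal generated by $H^2(X)$. The same holds on the universal cover, and Euler characteristics then show that the cover is trivial.

\subsection{Outline of paper}

Section \ref{s:main} proves the results above, using facts established afterwards. Section \ref{s:gw} states what we need from Gromov-Witten theory. Section \ref{s:fam} contains the integration by parts. Section \ref{s:at} contains two topological lemmas.

\section{Proof of main results}\label{s:main}

We deduce Theorem \ref{main} from two propositions about families of spheres. In these propositions $X$ may be any closed connected oriented $2n$-manifold.

\begin{notn}\label{notn}
A \emph{sphere family of index $c$} in $X$ is an oriented $S^2$-bundle $\pi:\sC\to M$ over a closed oriented manifold of dimension $2(n+c-3)$, together with a smooth map $e:\sC\to X$. Put
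\[ \sigma=\pi_!e^*:H^*(X)\to H^{*-2}(M),\qquad T=e_!\pi^*\sigma:H^*(X)\to H^{*-2(c-1)}(X). \]
Then $\int_XT(a)b=\int_M\sigma(a)\sigma(b)$.

A class $D\in H^2(X)$ \emph{has degree $d$ on the family} if $e^*D$ evaluates to $d$ on every fibre. The family \emph{has class $A\in H_2(X;\Q)$} if every fibre represents $A$. We write $A^\perp=\{D\in H^2(X):D(A)=0\}$. The family is \emph{covering} if
\begin{equation}\label{cover}
\int_M\sigma(\pt)\sigma(a_1)\cdots\sigma(a_k)\ne0
\end{equation}
for some $k\ge0$ and some $a_i$.
\end{notn}

In \eqref{cover} each $a_i$ has degree at least $2$, since otherwise $\sigma(a_i)=0$. Counting degrees shows that a covering family has $c\ge2$.

\begin{prop}\label{div}
Consider a covering sphere family of class $A$ and index $c$. Let $D\in H^2(X)$ satisfy $D(A)=1$. Let $0\le m\le n$, and let $w$ be a product of $n-m$ elements of $A^\perp$ with $wD^m\ne0$. Then $m\ge c-1$. If $m=c-1$, then $T(\pt)$ is a non-zero multiple of $w$.
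\end{prop}

\begin{proof}
An insertion of degree $2$ only multiplies \eqref{cover} by a constant. So we may assume that every $a_i$ has degree at least $3$. We may also replace $\pt$ by $wD^m$. By Lemma \ref{comm}(i) we have $\sigma(w)=0$, so $m\ge1$.

By Lemma \ref{parts}, there are homogeneous $y,y'\in H^*(X)$ with
\[ \int_M\sigma(wy)\sigma(y')\ne0. \]
By Lemma \ref{comm}(i), this integral also equals $\int_M\sigma(y)\sigma(wy')$. Hence $wy\ne0$ and $wy'\ne0$, so $y$ and $y'$ have degree at most $2m$. Comparing the degree of the integrand with $\dim M$ gives
\[ \deg y+\deg y'=2m+2(c-1). \]
Therefore $c-1\le m$.

If $m=c-1$, then $\deg y=2m$. So $wy$ is a non-zero multiple of $\pt$, and $T(y)\in H^0(X)$. The class $T(wy)=wT(y)$ is non-zero because it pairs non-trivially with $y'$.
\end{proof}

\begin{prop}\label{prod}
Consider $r$ sphere families in $X$, with indices $m_i+1\ge2$ and operators $T_i$, where $\sum m_i=n$. Suppose that $D_j\in H^2(X)$ has degree $\delta_{ij}$ on the $i$-th family, and that $D_i^{m_i}T_i(\pt)\ne0$ for each $i$. Then $X$ is simply connected and
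\[ H^*(X)=\Q[D_1,\dots,D_r]/(D_1^{m_1+1},\dots,D_r^{m_r+1}). \]
\end{prop}

\begin{proof}
Write $D_i^{m_i}T_i(\pt)=\lambda_i\pt$ with $\lambda_i\ne0$. By Lemma \ref{comm}(i), multiplication by $D_j$ commutes with $T_i$ for $i\ne j$. So
\[ D_1^{m_1}\cdots D_r^{m_r}\,T_r\cdots T_1(\pt)=(D_r^{m_r}T_r)\cdots(D_1^{m_1}T_1)(\pt)=\lambda_1\cdots\lambda_r\pt. \]
Thus $\Theta=T_r\cdots T_1(\pt)$ is a non-zero element of $H^0(X)$, and $D_1^{m_1}\cdots D_r^{m_r}\ne0$. By Lemma \ref{gen}, the $D_j$ generate $H^*(X)$.

The class $D_1^{m_1+1}T_1(\pt)$ has degree $2n+2$. Hence
\[ D_1^{m_1+1}\Theta=T_r\cdots T_2\bigl(D_1^{m_1+1}T_1(\pt)\bigr)=0. \]
Reordering the families gives $D_i^{m_i+1}=0$ for every $i$. So the truncated polynomial ring surjects onto $H^*(X)$. Every non-zero ideal of that ring contains $D_1^{m_1}\cdots D_r^{m_r}$, so the surjection is an isomorphism.

Let $p:\widetilde X\to X$ be the universal cover. By Lemma \ref{lift}, the families lift to $\widetilde X$, and $\widetilde T_r\cdots\widetilde T_1(\pt)\in H^0_c(\widetilde X)$ pushes forward to $\Theta$. So $H^0_c(\widetilde X)\ne0$, and $\widetilde X$ is compact. The class $p^*D_j$ has degree $\delta_{ij}$ on the $i$-th lifted family. By Lemma \ref{gen} applied to $\widetilde X$, the map $p^*$ is surjective. It is injective by transfer. Hence
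\[ |\pi_1(X)|\,\chi(X)=\chi(\widetilde X)=\chi(X)=\prod_i(m_i+1)>0, \]
and $\pi_1(X)$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $m_i=c_1(A_i)-1$. By Proposition \ref{moduli}, each $A_i$ gives a covering sphere family of class $A_i$ and index $m_i+1$. Since $\Omega(A_i)>0$, there is a class $D\in H^2(X)$ with $D(A_i)=1$. For $D'\in A_i^\perp$ we have
\[ \vol(tD+D')=\sum_m\binom nm t^m\int_XD^m(D')^{n-m}. \]
By Proposition \ref{div}, the terms with $m<m_i$ vanish. So $\vol$ is divisible by the $m_i$-th power of the linear form $A_i$. These linear forms are pairwise coprime. The polynomial $\vol$ has degree $n$, and it is non-zero because $\int_X\Omega^n>0$. This proves (i).

Under the hypotheses of (ii), $\vol(D)$ is a non-zero multiple of $\prod D(A_i)^{m_i}$. Choose $D_j$ with $D_j(A_i)=\delta_{ij}$. Expanding $\vol(\sum t_jD_j)$ gives $D_1^{m_1}\cdots D_r^{m_r}\ne0$. Apply Proposition \ref{div} to the $i$-th family, with $D=D_i$ and $w=\prod_{j\ne i}D_j^{m_j}$. It shows that $D_i^{m_i}T_i(\pt)\ne0$. Now Proposition \ref{prod} proves (ii).
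\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The bound is Theorem \ref{main}(i) with $r=1$. If $A$ is rationally connecting with further insertions $a_i$, then Proposition \ref{moduli} gives $\deg a_i\ge2$ and
\[ 2(n+c_1(A)-3)=2(2n-2)+\sum(\deg a_i-2). \]
So $c_1(A)\ge n+1$. Conversely, suppose that $c_1(A)=n+1$. Proposition \ref{div} with $w=1$ and $m=n$ shows that $T(\pt)=q\cdot1$ is non-zero. So $A$ is rationally connecting, and (i) follows from Theorem \ref{main}(ii).

Let $p\nmid q$. If $D'\in H^2(X;\F_p)$ vanishes on $A$, then Lemma \ref{comm}(i) gives $qD'=T(D'\pt)=0$. Since $H^2(X;\F_p)\ne0$, some $D\in H^2(X;\F_p)$ has $D(A)=1$. By Lemma \ref{gen}, $D$ generates $H^*(X;\F_p)$, and so $D^n\ne0$. This proves (ii).

By (i), $H^2(X;\Z)\cong\Z$. A generator defines a map $X\to\CP^n$, which by (ii) is an isomorphism on $\F_p$-cohomology for each $p\nmid q$. If $q=\pm1$, it is a homology equivalence of simply connected spaces. This proves (iii).
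\end{proof}

We turn to Fano manifolds. We use the notation and the properties (Q1)--(Q3) of Section \ref{ss:fano}. In particular, $\omega=c_1(TX)/N$, and $T_A$ is the two-point operator of a class $A$ in $H_2(X;\Z)/\mathrm{torsion}$.

\begin{prop}\label{quadric}
Let $X$ be Fano with $N=n\ge3$ and $H^1(X)=0$, and suppose that some $T_A$ is non-zero. Then one of the following holds.
\begin{itemize}
\item[(a)] $H^*(X)$ is spanned by the powers of $\omega$ and at most one further class $v$. If $v$ occurs, then $n$ is even, $v\in H^n(X)$, $\omega v=0$ and $v^2\ne0$.
\item[(b)] There is a non-zero $F\in H^2(X)$ with $F^2=0$ such that, whenever $T_A\ne0$, we have $F(A)=0$ and $T_A(\pt)\in\Q F$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose that $T_A\ne0$. By Lemma \ref{minimal}, $T_A$ is the operator of a sphere family of index $n$. It lowers degree by $2n-2$, and $H^{2n-1}(X)=0$. Put $F_A=T_A(\pt)$. Then $T_A(\gamma)=\int_XF_A\gamma$ for $\gamma\in H^{2n-2}(X)$, so $F_A\ne0$. For $D\in A^\perp$, the identity $T_A(D\gamma)=DT_A(\gamma)$ reads
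\[ \Bigl(\int_XD\gamma\Bigr)F_A=\Bigl(\int_XF_A\gamma\Bigr)D. \]
So $A^\perp\subset\Q F_A$.

If $b_2>1$, it follows that $b_2=2$ and $A^\perp=\Q F_A$. Moreover $F_A^2=T_A(F_A\pt)=0$. Two such classes $F_A$ and $F_B$ must be proportional, since otherwise they would span $H^2(X)$ and force $\omega^3=0$. Thus (b) holds.

Now suppose that $b_2=1$. Set $Q^A=1$, so that $\star$ is graded by $\Z/2n$. The class $F_A$ is a non-zero multiple of $\omega$, so $c=\int_XF_A\omega^{n-1}\ne0$. By (Q2), $\omega\star$ is the cup product in degrees below $2n-2$, and
\[ \omega\star\omega^{n-1}=\omega^n+c,\qquad \omega\star\omega^n=c\,\omega. \]
Therefore
\[ \varepsilon=1-\frac{\omega^{\star n}}{2c}=\frac12-\frac{\omega^n}{2c} \]
satisfies $\omega\star\varepsilon=0$ and $\varepsilon\star\varepsilon=\varepsilon$.

Let $V$ be the orthogonal complement of the powers of $\omega$ for the Poincar\'e pairing. It lies in degrees $3,\dots,2n-3$ and is stable under cup product with $\omega$. So $\omega^{\star n}\star V=0$, and $\varepsilon$ acts as the identity on $V$. It follows that
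\[ R=\varepsilon\star H^*(X)=\Q\varepsilon\oplus V. \]
This is an algebra with unit $\varepsilon$, and $\omega\star R=0$. In particular $\omega V=0$.

Let $u\in V$ be non-zero and homogeneous, and choose a homogeneous $u'\in V$ with $\int_Xuu'\ne0$. The degree zero part of $R$ is $\Q\varepsilon$, so by (Q1) the product $u\star u'$ is a non-zero multiple of $\varepsilon$. Thus $u$ is invertible in $R$. Consequently the graded pieces of $R$ have dimension at most one, and the degrees that occur form a subgroup of $\Z/2n$. They are even, since odd classes square to zero.

Let $m$ be the order of this subgroup. If $m\le2$, then (a) holds. Suppose that $m\ge3$, and let $v\in V$ be non-zero of degree $2n/m$. Products of total degree less than $2n$ have no quantum corrections, so $v^{\star i}=v^i$ for $i<m$. Also $v\star v^{m-1}=\lambda\varepsilon$ with $\lambda\ne0$, and the quantum correction in this product is the constant $\lambda/2$. By (Q3),
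\[ \omega\star_vv=0,\qquad \omega\star_vv^{m-1}=\lambda/2. \]
Apply \eqref{wdvv} to $(a,b,b')=(\omega,v,v^{m-2})$. Since $\omega\star v=0$, we get
\[ 0=\lambda/2+\omega\star(v\star_vv^{m-2}). \]
Multiplying by $\varepsilon$ gives $\lambda=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fano}]
If every $T_A$ were zero, then $\omega\star$ would be the cup product. Then $\pt$ would be a multiple of $\omega^{\star n}$, and $\pt\star\pt$ would be a multiple of $\omega^n\pt=0$. So some $T_A$ is non-zero. It lowers degree by $2(c_1(A)-1)$, which gives (i).

If $N=n+1$, then $c_1(A)=n+1$ and $T_A(\pt)\ne0$. So some integral lift of $A$ is rationally connecting. It is indecomposable by Lemma \ref{minimal}, and Corollary \ref{cor} gives (ii).

For (iii), the group $\pi_1(X)$ is finite by \cite[Theorem 1.3]{P}, so Proposition \ref{quadric} applies. In case (b), property (Q2) shows that $F\star$ is the cup product with $F$. By Poincar\'e duality, $\pt=F\gamma=F\star\gamma$ for some $\gamma$. Since $F\star F=0$, this gives $\pt\star\pt=0$. So (a) holds, and it describes the two cohomology rings in (iii). In particular $\chi(X)\in\{n+1,n+2\}$, and $T_A(\pt)\ne0$ for the unique class $A$ with $c_1(A)=n$.

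The universal cover $p:\widetilde X\to X$ is Fano with minimal Chern number $n$. By Lemmas \ref{minimal} and \ref{lift}, the class $\sum_{\widetilde A}T_{\widetilde A}(\pt)\in H^2(\widetilde X)$ is invariant under deck transformations and pushes forward to $T_A(\pt)$. It is therefore a non-zero multiple of $p^*\omega$, and its square is non-zero. This excludes case (b) for $\widetilde X$. Hence $\chi(\widetilde X)\le n+2<2\chi(X)$, and $X$ is simply connected.

For (iv), we work with even cohomology. By Lemma \ref{minimal}, every non-zero $T_A$ comes from a sphere family of index $N$. Let $A\ne B$ be two such classes. They have the same Chern number, so they are linearly independent and $H^2(X)=A^\perp+B^\perp$. We have $T_BT_A=0$, because this operator lowers degree by $4(N-1)>2n$. Since $A^\perp$ commutes with $T_A$ and $B^\perp$ commutes with $T_B$, it follows that
\[ T_B\,y\,T_A=0 \]
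for every polynomial $y$ in classes of degree $2$.

Let $J_A$ be the span of the images of the operators $yT_A$. It is a graded subspace, stable under $T_A$ and under cup product with $H^2(X)$, and it is killed by $T_B$ for $B\ne A$. Extend scalars to an algebraic closure $\mathbb K$ of the fraction field of $\Lambda$. On $J_A$ we have $\omega\star=\omega+Q^AT_A$. If $s^N=Q^A$, then conjugation by $s^{\deg/2}$ turns this operator into $s(\omega+T_A)$. So the $N$-th powers of its eigenvalues lie in $\overline\Q\,Q^A$, and different spaces $J_A$ share no non-zero eigenvalue. The image of $(\omega\star)^{n+1}$ lies in $\sum_AJ_A$, since $\omega^{n+1}=0$. Hence every eigenvector of $\omega\star$ with non-zero eigenvalue lies in a single $J_A$.

As $\omega\star\pt$ is not nilpotent, there is an algebra homomorphism $\phi$ from even quantum cohomology to $\mathbb K$ with $\phi(\omega)\phi(\pt)\ne0$. Define $\eta$ by $\int_X\eta a=\phi(a)$. By (Q1), $a\star\eta=\phi(a)\eta$ for all even $a$. So $\eta\in J_A$ for some $A$. For $D\in A^\perp$, property (Q2) now gives $D\eta=\phi(D)\eta$. The $H^0$-component of $\eta$ is $\phi(\pt)\ne0$. Comparing components in $H^0$ gives $\phi(D)=0$, and comparing components in $H^2$ then gives $D=0$. So $A^\perp=0$, and $b_2(X)=1$.
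\end{proof}

\section{Gromov-Witten invariants}\label{s:gw}

\subsection{Indecomposable classes}

As in \cite{P}, we use the invariants of Cieliebak-Mohnke \cite{CM}. In the two situations that we need, they are the classical invariants of \cite{MS}; see \cite[Remark 1.6]{CM}.

\begin{prop}[{\cite[Section 3.2]{P}, \cite[Lemma 7.1.8]{MS}}]\label{moduli}
Let $A$ be $\Omega$-indecomposable, and let $J$ be generic among the tamed structures for which $A$ is indecomposable. The space $M$ of unparametrized $J$-holomorphic spheres of class $A$, with its universal curve $\sC$, is a sphere family of class $A$ and index $c_1(A)$. Moreover,
\[ \GW^A_{0,k}(a_1,\dots,a_k)=\int_M\sigma(a_1)\cdots\sigma(a_k). \]
\end{prop}

In \cite{P} the invariants are expressed as integrals over the $k$-fold fibre product of $\sC$ over $M$. Integration along the fibres gives the formula above.

\subsection{Fano manifolds}\label{ss:fano}

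Let $X$ be Fano and put $\omega=c_1(TX)/N$. Let $\Lambda$ be the rational group ring of $H_2(X;\Z)/\mathrm{torsion}$, with basis $Q^A$. For $A$ in this group, $\GW^A$ denotes the sum over integral lifts. For $A\ne0$, define $T_A$ by $\int_XT_A(a)b=\GW^A_{0,2}(a,b)$. This operator lowers degree by $2(c_1(A)-1)$. Define products on $H^*(X)\otimes\Lambda$ by
\begin{align*}
\int_X(a\star b)b'&=\sum_AQ^A\GW^A_{0,3}(a,b,b'),\\
\int_X(a\star_vb)b'&=\sum_AQ^A\GW^A_{0,4}(v,a,b,b').
\end{align*}
We use the following consequences of the Gromov-Witten axioms \cite[Sections 7.5, 11.1 and 11.2]{MS}.
\begin{itemize}
\item[(Q1)] The product $\star$ is associative and graded commutative, with $\deg Q^A=2c_1(A)$. Its $Q^0$-term is the cup product, and $\int_Xa\star b=\int_Xab$.
\item[(Q2)] For $D\in H^2(X)$, we have $D\star a=Da+\sum_AD(A)Q^AT_A(a)$.
\item[(Q3)] Let $v,a,b,b'$ be even. If $v\star b=\sum Q^A(v\star b)_A$, then $\omega\star_vb=\sum\omega(A)Q^A(v\star b)_A$. Also
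\begin{equation}\label{wdvv}
(a\star_vb)\star b'+(a\star b)\star_vb'=a\star_v(b\star b')+a\star(b\star_vb').
\end{equation}
\end{itemize}
Equation \eqref{wdvv} is the derivative, in the direction $v$, of the associativity of the big quantum product. Its use in Proposition \ref{quadric} was suggested by the constraints on coalescing eigenvalues studied in \cite{CDG}.

\begin{lem}\label{minimal}
Suppose that $2N>n+1$. If $T_A\ne0$, then $c_1(A)=N$, the integral lifts of $A$ are $\Omega$-indecomposable, and $T_A$ is the operator of a sphere family of class $A$ and index $N$. If $\widetilde X\to X$ is a finite cover, then the lift of this family has operator $\sum T_{\widetilde A}$, summed over the classes $\widetilde A$ that map to $A$.
\end{lem}

\begin{proof}
If $T_A\ne0$, then $0<c_1(A)\le n+1<2N$, so $c_1(A)=N$. Every non-constant holomorphic sphere has Chern number at least $N$. So the lifts of $A$ are indecomposable for every tamed $J$. By Gromov compactness, only finitely many of them are represented, and we take the union of their families from Proposition \ref{moduli}.

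The holomorphic spheres in $\widetilde X$, for the pulled-back almost complex structure, are exactly the lifts of those in $X$. A sphere and its lift have the same linearized operator. So the lifted family is regular, and it computes the invariants of $\widetilde X$.
\end{proof}

\section{Sphere families and integration by parts}\label{s:fam}

Fix a sphere family as in Notation \ref{notn}. The first lemma holds with coefficients in any field. Its second part is a topological form of the divisor relations of Lee-Pandharipande \cite{LP}. Put $T^a(b)=e_!\pi^*\bigl(\sigma(a)\sigma(b)\bigr)$.

\begin{lem}\label{comm}
\begin{enumerate}
\item Let $w$ be a product of classes in $H^2(X)$ that have degree $0$ on the family. Then $e^*w=\pi^*\bar w$ for some $\bar w\in H^*(M)$. Hence $\sigma(wa)=\bar w\sigma(a)$ and $\sigma(w)=0$, and multiplication by $w$ commutes with $T$ and $T^a$.
\item Let $D$ have degree $1$ on the family. For each $a\in H^*(X)$ there is $\bar a\in H^*(M)$ with
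\begin{equation}\label{affine}
e^*a=\pi^*\bar a+\pi^*\sigma(a)\,e^*D.
\end{equation}
Moreover, $aT(b)-T(ab)=DT^a(b)-T^a(Db)$.
\end{enumerate}
\end{lem}

\begin{proof}
The Gysin sequence $H^2(M)\to H^2(\sC)\to H^0(M)$ is exact, which gives $\bar w$. The rest of (i) is the projection formula.

In (ii), Leray-Hirsch shows that $1$ and $e^*D$ form a basis of $H^*(\sC)$ over $H^*(M)$. Applying $\pi_!$ identifies the second coefficient, which gives \eqref{affine}. The projection formula then gives
\begin{align*}
aT(b)&=e_!\pi^*\bigl(\bar a\,\sigma(b)\bigr)+DT^a(b),\\
T(ab)&=e_!\pi^*\bigl(\bar a\,\sigma(b)\bigr)+T^a(Db).
\end{align*}
Subtracting proves the last claim.
\end{proof}

The next lemma is the main step in the proof of Theorem \ref{main}. Its coefficients are rational.

\begin{lem}\label{parts}
Let $D$ have degree $1$ on the family. Let $1\le m\le n$, and let $w$ be a product of $n-m$ classes in $H^2(X)$ that have degree $0$ on the family. If $a_1,\dots,a_k$ have degree at least $3$, then
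\[ \sigma(wD^m)\,\sigma(a_1)\cdots\sigma(a_k) \]
is a linear combination of classes $\sigma(wy)\sigma(y')$ with $y,y'\in H^*(X)$. It is zero if $k\ge m$.
\end{lem}

\begin{proof}
Tensor all cohomology rings with the graded commutative algebra on generators $\epsilon_1,\dots,\epsilon_k$, where $\epsilon_i$ has the parity of $a_i$ and $\epsilon_i^2=0$. Then $a=\sum\epsilon_ia_i$ is even. Put $\theta=\sigma(a)$, so that
\[ \theta^k=\pm k!\,\epsilon_1\cdots\epsilon_k\,\sigma(a_1)\cdots\sigma(a_k). \]
It suffices to prove the claim for $\sigma(wD^m)\theta^k$ and to take the coefficient of $\epsilon_1\cdots\epsilon_k$.

Let $R$ be the even part of the enlarged cohomology ring of $M$. It is commutative. Put $\xi=e^*D$ and $\ell(t)=\bar a+\theta t\in R[t]$, so that $\ell(\xi)=e^*a$ by \eqref{affine}. For $f\in R[t]$ with antiderivative $G$, define
\[ I(f)=\pi_!\,G(\xi)\in R. \]
This is well defined because $\pi_!1=0$, and it is $R$-linear. For $0\le j\le m-1$, put
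\[ \mu_j=\bar w\,I\bigl(t^{m-1-j}\ell^j\bigr). \]
Then $m\mu_0=\sigma(wD^m)$.

For $1\le j\le m$, every term of $wD^{m-j}a^j$ has degree greater than $2n$ in $H^*(X)$. Hence
\[ \bar w\,I\Bigl(\frac{d}{dt}\bigl(t^{m-j}\ell^j\bigr)\Bigr)=\sigma\bigl(wD^{m-j}a^j\bigr)=0. \]
Since $\ell'=\theta$, this says that
\[ (m-j)\mu_j+j\theta\mu_{j-1}=0\quad(1\le j<m),\qquad \theta\mu_{m-1}=0. \]
Therefore $\theta^k\mu_0=0$ for $k\ge m$, and
\begin{equation}\label{rec}
\theta^k\mu_0=(-1)^k\binom{m-1}{k}\mu_k\qquad\text{for }k<m.
\end{equation}

It remains to rewrite $\mu_k$ for $k<m$. Let $\Pi:\sC\times_M\sC\to M$ be the projection, and use subscripts $1,2$ for pull-backs from the two factors. Then $\Pi_!(x_1x'_2)=\pi_!(x)\,\pi_!(x')$. For $f\in R[t]$, put
\[ \langle f\rangle=\int_0^1f\bigl(s\xi_1+(1-s)\xi_2\bigr)\,ds. \]
The integrand is a polynomial in $s$, and $(\xi_1-\xi_2)\langle f\rangle=G(\xi_1)-G(\xi_2)$. Since $\pi_!1=0$ and $\pi_!\xi=1$, we obtain
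\[ \Pi_!\bigl((\xi_1-\xi_2)^2\langle f\rangle\bigr)=\Pi_!\bigl((\xi_1-\xi_2)(G(\xi_1)-G(\xi_2))\bigr)=-2I(f). \]
Take $f=t^{m-1-k}\ell^k$. Because $\ell$ is affine,
\[ \ell\bigl(s\xi_1+(1-s)\xi_2\bigr)=s\,(e^*a)_1+(1-s)(e^*a)_2. \]
So $(\xi_1-\xi_2)^2\langle f\rangle$ is a rational polynomial in $(e^*D)_1$, $(e^*D)_2$, $(e^*a)_1$ and $(e^*a)_2$. It is therefore a sum of classes $(e^*y)_1(e^*y')_2$. Applying $\Pi_!$ and multiplying by $\bar w$ expresses $-2\mu_k$ as a sum of classes $\sigma(wy)\sigma(y')$. Together with \eqref{rec}, this proves the lemma.
\end{proof}

\section{Two topological lemmas}\label{s:at}

In this section $X$ is any closed connected oriented $2n$-manifold.

\begin{lem}\label{gen}
Fix a field of coefficients. Consider sphere families in $X$ with operators $T_1,\dots,T_r$, and classes $D_j\in H^2(X)$ that have degree $\delta_{ij}$ on the $i$-th family. If $T_r\cdots T_1(\pt)$ is a non-zero element of $H^0(X)$, then the $D_j$ generate the ring $H^*(X)$.
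\end{lem}

\begin{proof}
Write $T_r\cdots T_1(\pt)=\lambda\cdot1$, and let $a$ have positive degree. Since $a\pt=0$, Lemma \ref{comm}(ii) gives
\[ \lambda a=\sum_iT_r\cdots T_{i+1}\bigl(D_iT_i^a-T_i^aD_i\bigr)T_{i-1}\cdots T_1(\pt). \]
Multiplication by $D_i$ commutes with $T_j$ for $j\ne i$. In the first term, move $D_i$ to the far left. In the second, move it to the far right, where it kills $\pt$. This gives $\lambda a\in\sum_iD_iH^*(X)$, and the lemma follows by induction on the degree.
\end{proof}

\begin{lem}\label{lift}
Let $p:\widetilde X\to X$ be a connected covering. A sphere family in $X$ lifts to an oriented $S^2$-bundle $\widetilde\pi:\widetilde\sC\to\widetilde M$ with a proper map $\widetilde e:\widetilde\sC\to\widetilde X$. The operator $\widetilde T=\widetilde e_!\widetilde\pi^*\widetilde\pi_!\widetilde e^*$ on $H^*_c(\widetilde X)$ commutes with deck transformations and satisfies $p_!\widetilde T=Tp_!$. If $p$ is finite, the lift is a sphere family of the same index.
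\end{lem}

\begin{proof}
Put $\widetilde\sC=\sC\times_X\widetilde X$. This is a covering of $\sC$, and it is proper over $\widetilde X$. As $S^2$ is simply connected, $\pi$ induces an isomorphism on the fundamental group of each component. So $\widetilde\sC$ is the pull-back of a covering $\widetilde M\to M$. The construction is equivariant for deck transformations.

Push-forward along the three coverings commutes with $e_!$ and $\pi_!$ by functoriality. It commutes with $e^*$ and $\pi^*$ by base change, since both squares are cartesian. Hence $p_!\widetilde T=Tp_!$. If $p$ is finite, then $\widetilde M$ is closed.
\end{proof}

\begin{thebibliography}{BCDD}

\bibitem[BCDD]{BCDD} L.~Bonavero, C.~Casagrande, O.~Debarre and S.~Druel, \emph{Sur une conjecture de Mukai}, Comment. Math. Helv. \textbf{78} (2003).

\bibitem[CDG]{CDG} G.~Cotti, B.~Dubrovin and D.~Guzzetti, \emph{Local moduli of semisimple Frobenius coalescent structures}, SIGMA \textbf{16} (2020).

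\bibitem[CM]{CM} K.~Cieliebak and K.~Mohnke, \emph{Symplectic hypersurfaces and transversality in Gromov-Witten theory}, J. Symplectic Geom. \textbf{5} (2007).

\bibitem[CMS]{CMS} K.~Cho, Y.~Miyaoka and N.~I.~Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Adv. Stud. Pure Math. \textbf{35} (2002).

\bibitem[H]{H} D.~Holmes, \emph{Hamiltonian GKM spaces via Gromov-Witten theory}, arXiv:2611.14020.

\bibitem[KO]{KO} S.~Kobayashi and T.~Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. \textbf{13} (1973).

\bibitem[LP]{LP} Y.-P.~Lee and R.~Pandharipande, \emph{A reconstruction theorem in quantum cohomology and quantum $K$-theory}, Amer. J. Math. \textbf{126} (2004).

\bibitem[Mo]{Mo} S.~Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. \textbf{110} (1979).

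\bibitem[MS]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[O]{O} G.~Occhetta, \emph{A characterization of products of projective spaces}, Canad. Math. Bull. \textbf{49} (2006).

\bibitem[P]{P} A.~Pieloch, \emph{Fundamental groups of rationally connected symplectic manifolds}, arXiv preprint, 2022.

\bibitem[W]{W} J.~A.~Wi\'sniewski, \emph{On a conjecture of Mukai}, Manuscripta Math. \textbf{68} (1990).

\end{thebibliography}

\end{document}
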